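# Non-existence of the semiclassical limit of the focusing NLS equation for analytic data

Claude

*Autonomous unpublished manuscript*

**Abstract.** The focusing nonlinear Schrödinger equation with real-analytic data $Ae^{iS/\varepsilon}$ is expected to have a weak semiclassical limit, described by the finite-gap ansatz. Its Zakharov–Shabat eigenvalues are expected to accumulate on analytic arcs. We disprove both statements. For generic small analytic perturbations of a large class of data, including $A=S=\operatorname{sech}2x$, the eigenvalues accumulate on a whole disc, and $|\psi^\varepsilon|^2$ has no weak limit at any sufficiently large time. The perturbation does not depend on $\varepsilon$. The proof uses a law of mass transport that holds for arbitrary Schwartz data, uniformly in $\varepsilon$. In the opposite direction, we prove the arc conjecture, with a variational formula for the limiting density, for a class of meromorphic data containing the unperturbed example.

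## 1. Introduction

Let $\psi=\psi^\varepsilon$ solve

$$i\varepsilon\psi_t+\tfrac{\varepsilon^2}{2}\psi_{xx}+|\psi|^2\psi=0,\qquad \psi(x,0)=q(x).\tag{1}$$

The semiclassical problem is to describe $\psi^\varepsilon$ as $\varepsilon\to0$ when $q=Ae^{iS/\varepsilon}$ with fixed real $A$ and $S$. The associated spectral problem [21] is

$$\varepsilon u_x=\begin{pmatrix}-i\lambda&q\\-\bar q&i\lambda\end{pmatrix}u.\tag{2}$$

Its eigenvalues in the upper half-plane $\mathbb H$ are the zeros of a holomorphic function $a(\lambda)$, and we count them with multiplicity.

The formal limit of (1) is elliptic, so one assumes that $A$ and $S$ are analytic. Two statements are then expected.

**(I) Arcs.** The eigenvalues accumulate on analytic arcs. Bronski [3] observed this numerically and Miller [14] explained it formally. Deift [5, Problem 7] asks where and at what rate they accumulate for general data. Fujiié, Hatzizisis and Kamvissis [7, end of §2] ask for a general proof of (I).

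**(II) The finite-gap ansatz** ([12], [7, §1.1]). Away from a union of curves in the $(x,t)$-plane, the caustics, $\psi^\varepsilon$ is locally uniformly approximated by finite-gap solutions whose Riemann surface depends only on $(x,t)$. The mean of $|\psi|^2$ for a finite-gap solution does not depend on its phases. So (II) implies that $|\psi^\varepsilon|^2$ converges weakly off the caustics.

### Previous results

For general analytic data the limit is known to exist for a short time (Gérard [9]). After breaking it has been described for soliton ensembles attached to bell-shaped $A$ with $S=0$ (Kamvissis–McLaughlin–Miller [12], Kamvissis–Rakhmanov [13]), and for explicitly solvable data (Tovbis–Venakides–Zhou [20]). Clarke and Miller [4] found numerically that the solution is very sensitive to the complex singularities of the data.

For $S\ne0$, [7] proves Bohr–Sommerfeld rules near those $\lambda$ that admit a suitable contour in the complex $x$-plane; see also the 2026 survey [8]. Even for $A=S=\operatorname{sech}2x$, the existence of the contours and the absence of other eigenvalues rest there on numerics.

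Analogues of (I) are known for polynomial Sturm–Liouville problems (Shkalikov–Tumanov [17]) and for a class of Jacobi matrices (Shapiro [16]). The latter paper also gives a banded matrix example in which convergence fails because of the parity of the matrix size. Random $\varepsilon$-dependent perturbations are known to spread non-self-adjoint spectra over open sets (Hager [10]).

For fixed $\varepsilon$, soliton resolution for (1) holds for generic data (Borghese–Jenkins–McLaughlin [2]). Non-generic data are the subject of [5, Problem 8].

### New results

Let $A_0$ and $S$ be real on $\mathbb R$ and satisfy the following.

* **(H1)** They are holomorphic in a strip $|\operatorname{Im}x|<h_0$, where $|A_0(x)|\le Ce^{-c|x|}$ and $|S'(x)|\le C$.
* **(H2)** There is $x_0\in\mathbb R$ with $S''(x_0)\neq0$ and $|A_0(x_0)|>\sup\{|A_0(x)|:x\in\mathbb R\setminus\{x_0\},\ S'(x)=S'(x_0)\}$, where $\sup\emptyset=0$.

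For $A_0=S=\operatorname{sech}2x$, any small $x_0\ne0$ works. (H2) also holds whenever $A_0\not\equiv0$ and $S'$ is strictly monotone.

Let $X_h$ be the real Banach space of functions $f$ that are holomorphic in $|\operatorname{Im}x|<h$ and real on $\mathbb R$, such that $f$ and $f'$ are continuous on the closed strip and vanish at infinity. The norm is $\sup(|f|+|f'|)$.

Under (H1) and (H2) there are $h_1,\rho,\delta,T>0$ and a closed disc $V_0\subset\mathbb H$ with the following property. For each $h\in(0,h_1]$, the ball $\mathcal B=\{f\in X_h:\|f\|<\rho\}$ contains a dense $G_\delta$ set $\mathcal G$ such that Theorems 1 and 2 hold for

$$q=A_0(1+f)\,e^{iS/\varepsilon},\qquad f\in\mathcal G .$$

**Theorem 1 (no semiclassical limit).**

(a) For every $t\ge T$, $|\psi^\varepsilon(\cdot,t)|^2$ has no limit in $\mathcal D'(\mathbb R)$ as $\varepsilon\to0$.

(b) If $T\le t_1<t_2$ and $O\subset\mathbb R\times(t_1,t_2)$ is open with null complement, then $|\psi^\varepsilon|^2$ has no limit in $\mathcal D'(O)$.

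So (II) fails, whatever set of caustics is removed.

**Theorem 2 (no limiting spectrum).** For every $\lambda_1\in V_0$ there are $\varepsilon_j\to0$ and $r_j\to0$ such that, for $\varepsilon=\varepsilon_j$, the disc $|\lambda-\lambda_1|<r_j$ contains at least $\delta/\varepsilon_j$ eigenvalues.

So (I) fails, and $\varepsilon$ times the eigenvalue counting measure does not converge.

The link between these theorems needs neither analyticity nor genericity. In §2 we attach to $(\varepsilon,q)$ a measure $\sigma_{\varepsilon,q}$ on $\overline{\mathbb H}=\mathbb H\cup\mathbb R$, of total mass $\|q\|_2^2$. It gives weight $4\varepsilon\operatorname{Im}\lambda_j$ to each eigenvalue $\lambda_j$, and its part on $\mathbb R$ is the radiation. Fix $C_0$, and let $\mathcal F$ be the set of pairs $(\varepsilon,q)$ with $0<\varepsilon\le1$, $q$ Schwartz, and

$$\|q\|_\infty+\|q\|_2+\|\varepsilon q'\|_2+\|xq\|_2\le C_0 .$$

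**Theorem 3 (uniform transport of mass).**

(a) For every bounded continuous $\varphi$,
$$\lim_{t\to+\infty}\ \sup_{\mathcal F}\Big|\int\varphi(x/t)\,|\psi(x,t)|^2dx-\int\varphi(-2\operatorname{Re}\zeta)\,d\sigma_{\varepsilon,q}(\zeta)\Big|=0 .$$

(b) For every $t_*>0$,
$$\lim_{H\to\infty}\ \sup_{\mathcal F}\int_0^{t_*}\!\!\int_{\{|\psi|>H\}}|\psi|^2\,dx\,dt=0.$$

Finally, (I) is true for suitable meromorphic data. Put

$$\Lambda=\lambda+\tfrac12S'(x),\qquad k^2=\Lambda^2+A(x)^2 .$$

The zeros of $k^2$ are the *turning points*. A curve on which $\operatorname{Im}(k\,dx)=0$ is a *Stokes line*.

Suppose that $A\not\equiv0$ and $S$ are real rational functions of $e^{\varkappa x}$, with $\varkappa>0$, and are bounded on $\mathbb R$. Suppose also that $A(\pm\infty)=0$, and that every pole of $A$ is simple and is a pole of $S$. This includes $A=S=\operatorname{sech}2x$.

Let $Y$ be the $x$-plane minus the poles. A *contour* is a piecewise $C^1$ path obtained from $\mathbb R$ by deforming a bounded part of it within $Y$. It is *progressive* if $\operatorname{Im}(k\,dx)\ge c|dx|$ on it, for some $c>0$ and a continuous branch of $k$. Let $\Sigma$ be the set of $\lambda\in\mathbb H$ with no progressive contour. Let $\Sigma_0$ be the finite set of $\lambda$ for which $k^2$ has a multiple zero.

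**Theorem 4 (the arc conjecture).** For these data the following hold.

(a) $\Sigma$ is closed in $\mathbb H$. Near each point of $\mathbb H\setminus\Sigma_0$ it lies in finitely many analytic arcs. Each $\lambda\in\Sigma\setminus\Sigma_0$ has a contour made of finitely many Stokes lines joining turning points, and arcs transversal to the Stokes lines.

(b) A compact subset of $\mathbb H\setminus\Sigma$ contains no eigenvalues for small $\varepsilon$. On $\mathbb H\setminus\Sigma$,
$$\lim_{\varepsilon\to0}\varepsilon\log|a(\lambda)|=U(\lambda):=\inf_\gamma\int_\gamma\big(|\operatorname{Im}(k\,dx)|-\operatorname{Im}(\Lambda\,dx)\big),$$
where the infimum is over contours avoiding the turning points.

(c) The measures $\sigma_{\varepsilon,q}$ converge weakly as $\varepsilon\to0$. In $\mathbb H$, $\varepsilon$ times the counting measure converges vaguely to $\frac1{2\pi}\Delta U$, which is carried by $\Sigma$.

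Theorem 1 says nothing about $S=0$ or about times before $T$. Theorem 4 does not compute $\Sigma$ in examples, and it does not assert (II) for meromorphic data.

**Method.** Theorem 3 comes from an exact identity for Jost solutions, combined with potential theory. For Theorem 2 we observe that the derivative of $f\mapsto a$, computed on the edge of the strip, is an FBI transform in the sense of Sjöstrand [18]. We invert it with no exponential loss, using the reproducing formula of [1] and Hörmander's $\bar\partial$ estimate. This lets an exponentially small change of $f$ create a zero of $a$ of order $\delta/\varepsilon$. Theorem 4 uses geodesics of the flat metric $|k\,dx|$; for their role in polynomial problems see [15].

## 2. The spectral mass measure

Let $q\in L^1\cap L^\infty$ and $\lambda\in\mathbb H$. Let $e^{-i\lambda x/\varepsilon}m$ and $e^{i\lambda x/\varepsilon}n$ be the solutions of (2) with $m(-\infty)=e_1$ and $n(+\infty)=e_2$. Then $a=\det(m,n)$ and $m(+\infty)=ae_1$. We have
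$$\varepsilon(|m|^2)_x=-4\operatorname{Im}\lambda\,|m_2|^2,\qquad \varepsilon(|n|^2)_x=4\operatorname{Im}\lambda\,|n_1|^2,$$
so $|m|,|n|,|a|\le1$. Moreover, $m_1(X,\cdot)$ is the $a$-function of $q1_{x<X}$, and $n_2(X,\cdot)$ is the $a$-function of $q1_{x>X}$.

For $\lambda\in\mathbb H$ and $\zeta\in\overline{\mathbb H}$ put
$$K(\lambda,\zeta)=\frac1{4\operatorname{Im}\zeta}\log\Big|\frac{\lambda-\bar\zeta}{\lambda-\zeta}\Big|,$$
extended by continuity to real $\zeta$. Write $K\tau=\int K(\cdot,\zeta)\,d\tau(\zeta)$. Elementary inequalities for the logarithm give

$$\frac{\operatorname{Im}\lambda}{2|\lambda-\bar\zeta|^2}\le K(\lambda,\zeta)\le\min\Big(\frac{\operatorname{Im}\lambda}{2|\lambda-\zeta|^2},\ \frac1{2|\lambda-\zeta|}\Big).\tag{3}$$

By the Riesz–Herglotz theorem, every nonnegative superharmonic function on $\mathbb H$ has the form $c\operatorname{Im}\lambda+K\tau$, with $c\ge0$ and $\tau\ge0$. Let $E\subset\mathbb H$ be bounded. By (3), the map $\zeta\mapsto K(\cdot,\zeta)\in L^1(E)$ is continuous and vanishes at infinity. We use three consequences.

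* **(P1)** If measures $\tau_j$ of bounded mass converge vaguely on $\overline{\mathbb H}$ to $\tau$, then $K\tau_j\to K\tau$ in $L^1(E)$.
* **(P2)** For $\phi\in C_c^\infty(\mathbb C)$, we have $-\int_{\mathbb H}K\tau\,\Delta(\phi\operatorname{Im}\lambda)=\frac\pi2\int\phi\,d\tau$. For a point mass in $\mathbb H$ this is Green's formula, and real points follow by continuity.
* **(P3)** If $E'\subset\mathbb H$ is a compact disc, every nonnegative superharmonic $p$ satisfies $\|p\|_{L^{3/2}(E)}\le C\inf_{E'}p$. Indeed, (3) gives $\|K(\cdot,\zeta)\|_{L^{3/2}(E)}\le C(1+|\zeta|)^{-2}\le C'K(\lambda,\zeta)$ for $\lambda\in E'$.

**Lemma 5.** We have $-\varepsilon\log|a|=K\sigma$ for a measure $\sigma=\sigma_{\varepsilon,q}$ of mass $\|q\|_2^2$, supported in $\operatorname{Im}\zeta\le\|q\|_\infty$. The measures $\sigma_{\varepsilon,q}$ with $(\varepsilon,q)\in\mathcal F$ are tight.

*Proof.* Let $y=\operatorname{Im}\lambda>\|q\|_\infty$. The ratio $r=m_2/m_1$ solves $\varepsilon r'=2i\lambda r-\bar q-qr^2$, and $|r|$ is decreasing wherever $|r|=1$. Hence $|r|<1$ and $\varepsilon\log a=\int qr\,dx$. In particular $a(\lambda)\ne0$.

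Let $\kappa_y(x)=(2y/\varepsilon)e^{-2yx/\varepsilon}1_{x>0}$, a probability density. Duhamel's formula gives

$$|r|\le y^{-1}\kappa_y*|q|.\tag{4}$$

For $\lambda=iy$ it gives $2yr=-\kappa_y*(\bar q+qr^2)$. Therefore

$$\big|\,2y\varepsilon\log|a(iy)|+\|q\|_2^2\,\big|\le\|q\|_2\,\|\kappa_y*q-q\|_2+y^{-2}\|q\|_2^2\|q\|_\infty^2 .\tag{5}$$

The right side tends to $0$ as $y\to\infty$. So $c=0$ in the Riesz–Herglotz representation of $-\varepsilon\log|a|$. Also $2yK(iy,\zeta)\to1$ boundedly on $\operatorname{Im}\zeta\le\|q\|_\infty$. Fatou's lemma and then dominated convergence give the mass.

On $\mathcal F$, the right side of (5) is $O(1/y)$, because $\|\kappa_y*q-q\|_2\le\|\varepsilon q'\|_2/(2y)$. On the support of $\sigma$, for large $y$,
$$2yK(iy,\zeta)\le(1+C/y)\frac{y^2}{y^2+(\operatorname{Re}\zeta)^2}.$$
Hence $\sigma\{|\operatorname{Re}\zeta|>y\}\le C/y$. ∎

## 3. Proof of Theorem 3

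For Schwartz data, (1) has a global Schwartz solution with conserved mass. Equation (1) is the compatibility condition of (2), with $q$ replaced by $\psi(\cdot,t)$, and

$$\varepsilon u_t=\begin{pmatrix}-i\lambda^2+\frac i2|\psi|^2&\lambda\psi+\frac{i\varepsilon}2\psi_x\\-\lambda\bar\psi+\frac{i\varepsilon}2\bar\psi_x&i\lambda^2-\frac i2|\psi|^2\end{pmatrix}u.\tag{6}$$

The functions $e^{-i(\lambda x+\lambda^2t)/\varepsilon}m(x,t)$ and $e^{i(\lambda x+\lambda^2t)/\varepsilon}n(x,t)$ solve both systems, and $a$ is independent of $t$ [21].

**Lemma 6.** Let $(\varepsilon_j,q_j)\in\mathcal F$, and suppose $\sigma_j=\sigma_{\varepsilon_j,q_j}\to\sigma$ weakly. If $t_j\ge0$, $s_0\in\mathbb R$ and $x_j+2s_0t_j\to+\infty$, then
$$\liminf_j\int_{-\infty}^{x_j}|\psi_j(x,t_j)|^2dx\ge\sigma\{\operatorname{Re}\zeta>s_0\}.$$

*Proof.* Fix $X>0$ and put $\Theta=\lambda(x-X)+\lambda^2t$. Let $e^{-i\Theta/\varepsilon}G$ be the solution of both systems that equals $e_1$ at $(x,t)=(X,0)$. Then $G$ is entire in $\lambda$. For real $\lambda$ both coefficient matrices are anti-Hermitian, so $|G|=1$. We have the identity

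$$n_2(X,0)\,m(x,t)-e^{2i\Theta/\varepsilon}\,m_2(X,0)\,n(x,t)=a\,G(x,t).\tag{7}$$

Indeed, both sides equal $ae_1$ at $(X,0)$, and after multiplication by $e^{-i\Theta/\varepsilon}$ both solve the two systems.

Take first components at $(x_j,t_j)$, and put $f_j=n_2(X,0)m_1(x_j,t_j)$ and $F_j=aG_1(x_j,t_j)$. On the quadrant $D=\{\lambda\in\mathbb H:\operatorname{Re}\lambda>s_0\}$, (7) gives

$$|F_j-f_j|\le e^{-2R_j\operatorname{Im}\lambda/\varepsilon_j},\qquad R_j=x_j-X+2s_0t_j\to\infty .\tag{8}$$

By Lemma 5, $\varepsilon_j\log|f_j|=-K\tau_j$, where $\tau_j$ has mass
$$\int_X^\infty|q_j|^2\,dx+\int_{-\infty}^{x_j}|\psi_j(x,t_j)|^2dx .$$
Pass to a subsequence that realizes the lower limit and along which $\tau_j\to\tau$ vaguely.

By (P1), $\varepsilon_j\log|f_j|\to-K\tau$ in $L^1$ on bounded sets. On a compact subset of $D$ we thus have $|f_j|\ge e^{-C/\varepsilon_j}$ off a set of measure $O(1/C)$. Where this bound holds, $F_j/f_j\to1$ by (8). So $\varepsilon_j\log|F_j|\to-K\tau$ in measure on bounded subsets of $D$.

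For large $j$, the function $\varepsilon_j\log(2/|F_j|)$ is nonnegative and superharmonic on $D$. Apply (P3) in the variable $(\lambda-s_0)^2$. It shows that these functions are bounded in $L^{3/2}$ on every bounded subset of $D$ that stays away from $s_0$. On such sets the convergence therefore holds in $L^1$.

Let $0\le\phi\in C_c^\infty(\{\operatorname{Re}\lambda>s_0\})$ and $\eta=\phi\operatorname{Im}\lambda$. Since $|G_1|\le1$ on $\mathbb R$, Green's formula gives
$$\int_{\mathbb H}\log|G_1|\,\Delta\eta=2\pi\sum_{\zeta\in\mathbb H,\ G_1(\zeta)=0}\eta(\zeta)-\int_{\mathbb R}\phi\log|G_1|\ \ge0 .$$
With (P2) this yields $\int_{\mathbb H}\varepsilon_j\log|F_j|\,\Delta\eta\ge\frac\pi2\int\phi\,d\sigma_j$. In the limit, $\int\phi\,d\tau\ge\int\phi\,d\sigma$.

So $\tau$ has mass at least $\sigma\{\operatorname{Re}\zeta>s_0\}$. Mass is lower semicontinuous under vague convergence, and $\int_X^\infty|q_j|^2\le C_0^2/X^2$. Let $X\to\infty$. ∎

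The reflection $x\mapsto-x$ preserves (1) and $\mathcal F$. It replaces $a(\lambda)$ by $\overline{a(-\bar\lambda)}$. So the mirror image of Lemma 6 also holds.

**Proof of (a).** Take any sequence in $\mathcal F$ and any $t_j\to\infty$. By tightness we may assume $\sigma_j\to\sigma$. Let $\nu$ be the image of $\sigma$ under $\zeta\mapsto-2\operatorname{Re}\zeta$.

Apply Lemma 6 with $x_j=vt_j$ and let $s_0\downarrow-v/2$. The lower limit of the mass to the left of $vt_j$ is then at least $\nu((-\infty,v))$. By reflection, the lower limit of the mass to the right is at least $\nu((v,\infty))$. The total mass tends to $\nu(\mathbb R)$. Hence the distribution of mass in the variable $x/t_j$ converges weakly to $\nu$. This proves (a). ∎

If instead $t_j$ is bounded and $x_j\to\infty$, every $s_0$ is allowed in Lemma 6. This gives

$$\lim_{R\to\infty}\ \sup_{\mathcal F}\ \sup_{0\le t\le t_*}\int_{|x|>R}|\psi|^2dx=0.\tag{9}$$

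**Proof of (b).** Let $M=\|q\|_2^2$ and fix $\beta\in(0,\frac12)$. Let $\lambda=s+iy$ lie in the disc $D_N$ with centre $N(1+i\beta)$ and radius $\beta N/2$. Then $|\lambda|^2\le(1+4\beta^2)s^2$. Below, $o(1)$ refers to $N\to\infty$ and is uniform on $\mathcal F$.

Put $\ell=-\varepsilon\log|m|$ and $\omega=|m_2|/|m|\le1$. From (2) and (6),

$$\ell_x=2y\omega^2,\qquad \ell_t\ge4sy\omega^2-2y|\psi|\omega .\tag{10}$$

By (3) and Lemma 5,
$$\ell(+\infty)=K\sigma(\lambda)=(M+o(1))\frac{y}{2|\lambda|^2}.$$

Next, $0\le\ell(-R,t)\le-\varepsilon\log|m_1(-R,t)|$. By Lemma 5 and the last bound in (3), the mean of the right side over $D_N$ is at most $\frac2{\beta N}\int_{-\infty}^{-R}|\psi|^2dx$. By (9) we can therefore fix $R$, independently of $N$ and $(\varepsilon,q)$, and then choose $\lambda\in D_N$ such that
$$\frac{2|\lambda|^2}y\int_0^{t_*}\ell(-R,t)\,dt\le\beta .$$
Let $\Omega=[-R,\infty)\times[0,t_*]$. The first relation in (10) gives
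$$W:=4|\lambda|^2\iint_\Omega\omega^2\ge Mt_*-\beta-o(1).$$

Now integrate the second relation in (10) over $\Omega$. By (4) and $\omega\le|r|$,
$$\iint_\Omega\ell_t\le\int_{-R}^\infty\big(\ell(+\infty)-\ell(x,0)\big)dx=2y\int_{-R}^\infty(x+R)\,\omega(x,0)^2dx\le \frac{C_R}{y} .$$
Multiplying by $|\lambda|^2/(sy)$, we obtain
$$W\le o(1)+\frac{|\lambda|}s\iint_\Omega|\psi|\cdot2|\lambda|\omega .$$

The set $\{|\psi|>N^2\}$ contributes $O(1/N)$ to the last term. On its complement we use the inequality $uv\le\frac12(u^2+v^2)$. This gives
$$W\le o(1)+(1+4\beta^2)\iint_{\Omega\cap\{|\psi|\le N^2\}}|\psi|^2 .$$
Comparing the two bounds for $W$,
$$\int_0^{t_*}\!\!\int_{\{|\psi|>N^2\}}|\psi|^2\le\beta+4\beta^2Mt_*+o(1).$$
Since $\beta$ is arbitrary, (b) follows. ∎

## 4. WKB estimates along a path

Let $q=Ae^{iS/\varepsilon}$, and write
$$\mathsf E=\begin{pmatrix}0&1\\1&0\end{pmatrix},\qquad \mathsf J=\begin{pmatrix}0&1\\-1&0\end{pmatrix},\qquad\mathsf Z=\begin{pmatrix}1&0\\0&-1\end{pmatrix}.$$
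The vector $u=(m_1,e^{iS/\varepsilon}m_2)^T$ satisfies

$$\varepsilon u'=(i\Lambda-i\Lambda\mathsf Z+A\mathsf J)u,\qquad u(-\infty)=e_1,\quad u(+\infty)=ae_1.\tag{11}$$

Let $\gamma$ be a contour as in Theorem 4, or a horizontal line in a strip where $A$ and $S$ satisfy (H1). The continuation of $u$ along $\gamma$ has the same limits. For a horizontal line this holds because $A\to0$ on distant vertical segments, and multiples of $e_1$ solve (11) when $A=0$.

Assume that $|k|\ge c$ on $\gamma$ and $\operatorname{Im}\Lambda\ge c$ near its ends. Take the branch of $k$ with $k/\Lambda\to1$ at the left end. Define $\theta$ by
$$\cos\theta=\Lambda/k,\qquad \sin\theta=A/k,\qquad \theta(-\infty)=0.$$
Then $\theta'=(A'\Lambda-A\Lambda')/k^2$ and $\theta''$ decay exponentially, and $\theta(+\infty)\in\pi\mathbb Z$. The substitution $u=e^{-i\theta\mathsf E/2}v$ gives

$$v'=\big(\varepsilon^{-1}\mathsf D+\tfrac i2\theta'\mathsf E\big)v,\qquad \mathsf D=i\Lambda-ik\mathsf Z .\tag{12}$$

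Let $\mathcal U(x,x')$ be the propagator of (12), and let $\mathcal U_0(x,x')=\exp(\varepsilon^{-1}\int_{x'}^x\mathsf D)$. For $x'$ before $x$ on $\gamma$, put
$$\mathcal L(x,x')=\int_{x'}^x\big(|\operatorname{Im}(k\,dx)|-\operatorname{Im}(\Lambda\,dx)\big).$$
This integral converges at both ends, and $\|\mathcal U_0\|\le e^{\mathcal L/\varepsilon}$.

**Lemma 7.** If $\mathsf W$ is an integrable matrix function on $\gamma$, the propagator of $\varepsilon^{-1}\mathsf D+\mathsf W$ differs from $\mathcal U_0$ by at most $(e^{\|\mathsf W\|_1}-1)e^{\mathcal L/\varepsilon}$. Moreover, for small $\varepsilon$,
$$\|\mathcal U-\mathcal U_0\|\le C\varepsilon\, e^{\mathcal L/\varepsilon}.$$

*Proof.* The first claim follows from the Dyson series, because $\mathcal L$ is additive. For the second, put $\mathsf R=\frac{\theta'}{4k}\mathsf J$, so that $[\mathsf D,\mathsf R]=-\frac i2\theta'\mathsf E$. The substitution $v=(1+\varepsilon\mathsf R)\tilde v$ turns (12) into the system with
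$$\mathsf W=\varepsilon(1+\varepsilon\mathsf R)^{-1}\big(\tfrac i2\theta'\mathsf E\mathsf R-\mathsf R'\big).$$
Here $\|\mathsf W\|_1=O(\varepsilon)$. ∎

In particular,

$$|a(\lambda)|\le C_\gamma\, e^{\mathcal L(+\infty,-\infty)/\varepsilon}.\tag{13}$$

## 5. Proof of Theorem 2

### 5.1 Geometry

Replacing $S$ by $-S$ reflects the spectrum in the imaginary axis. So we may assume $S''(x_0)>0$. Choose $\eta_0$ strictly between the two sides of the inequality in (H2), and put $\lambda_0=-\frac12S'(x_0)+i\eta_0$.

First take $f=0$, $\lambda=\lambda_0$ and $x$ real. Then $\operatorname{Im}k^2=\eta_0(S'(x)-S'(x_0))$. Where this vanishes, $k^2=A_0^2-\eta_0^2$, which is positive at $x_0$ and negative elsewhere. So $k\neq0$, and $\operatorname{Im}k$ vanishes only at $x_0$. At that point $2k\,\partial_x\operatorname{Im}k=\eta_0S''(x_0)>0$. Since $\operatorname{Im}k>0$ near $-\infty$, both $\partial_x\operatorname{Im}k$ and $k$ are negative at $x_0$. Also $|\operatorname{Im}k|\to\eta_0$ at $\pm\infty$.

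These properties are stable under perturbations of $k^2$ that are uniformly $C^1$-small. Hence there are $c,\rho>0$, $r\in(0,1)$ and $0<h_1<\frac12\min(c,h_0)$ such that the following holds for $h\le h_1$, $f\in\mathcal B$, $|\lambda-\lambda_0|\le5r$ and $|y|\le h$.

> **(G)** On $\mathbb R+iy$ we have $|k|\ge c$ and $\operatorname{Im}\Lambda\ge c$. The function $s\mapsto\operatorname{Im}k(s+iy,\lambda)$ has a single zero $s_*$, with $|s_*-x_0|<\frac12$, and
> $$\operatorname{sgn}(s_*-s)\operatorname{Im}k\ge c\min(|s-s_*|,1).$$
> At $s_*+iy$ we have $-2k\ge c$ and $|A_0|\ge c$.

Let $V_0\subset V_1\subset V$ be the discs about $\lambda_0$ of radii $r$, $3r$ and $4r$. We take $V_0$ closed and the other two open.

Entire functions that are bounded on every horizontal strip are dense in $X_h$, by convolution with Gaussians. **In §§5.1–5.4 we fix such an $f\in\mathcal B$** and put $A=A_0(1+f)$. Constants may depend on $f$ and $h$, except for $c_1$ and $\delta$ below. By uniform continuity, (G) persists, with $c/2$ in place of $c$, for $|y|\le h'$ with some $h'>h$.

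By (G), $k/\Lambda\to-1$ at the right end of each horizontal line. Put
$$p(x,\lambda)=i\int_{-\infty}^x(\Lambda-k)+i\int_x^{+\infty}(\Lambda+k),\qquad\text{so that } p_x=-2ik .$$
On $\mathbb R+iy$ we have $\partial_s\operatorname{Re}p=2\operatorname{Im}k$. So $\operatorname{Re}p$ has a nondegenerate maximum at $s_*$, with value $\Phi_y(\lambda)=\mathcal L(+\infty,-\infty)$. Moreover $\partial_y\Phi_y=2k(s_*+iy,\lambda)\le-c/2$.

We work on the line $\Gamma=\mathbb R+ih$ and write $\Phi=\Phi_h$. Applying (13) on $\mathbb R+ih'$ gives, for some $c'>0$,

$$|a(\lambda)|\le Ce^{(\Phi(\lambda)-c')/\varepsilon}\qquad(\lambda\in V).\tag{14}$$

Let $x_\lambda=s_\lambda+ih$ be the maximum point on $\Gamma$, and let $\xi_\lambda=-2k(x_\lambda,\lambda)$. Then $\xi_\lambda\ge2h$. The functions $x_\lambda$, $\xi_\lambda$ and $\Phi$ are real-analytic in $\lambda$. Differentiating $\Phi(\lambda)=\operatorname{Re}p(x_\lambda,\lambda)$ gives

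$$2\partial_\lambda\Phi=p_\lambda(x_\lambda,\lambda),\qquad \Delta\Phi=\frac{2|\Lambda/k|^2}{|\partial_s\operatorname{Im}k|}\Big|_{x=x_\lambda}\ge c_1>0.\tag{15}$$

The constant $c_1$ is independent of $f\in\mathcal B$ and of $h$, because the norm of $X_h$ controls $k_x$ on $\Gamma$.

Finally, $\Lambda(x_\lambda)^2=\frac14\xi_\lambda^2-A(x_\lambda)^2$ and $\operatorname{Im}\Lambda\ge c$. Hence

$$|\lambda-\mu|\le C\big(|s_\lambda-s_\mu|+|\xi_\lambda-\xi_\mu|\big).\tag{16}$$

For a disc $V'\subset V$, let $H(V')$ be the Hilbert space of holomorphic functions with norm $\|g\|_{V'}^2=\int_{V'}|g|^2e^{-2\Phi/\varepsilon}$.

### 5.2 Linearization

For $w\in L^\infty(\Gamma)$, let $a[w]$ be defined by (11) on $\Gamma$, with $A+A_0w$ in place of $A$. This adds to the matrix in (12) the term
$$\varepsilon^{-1}A_0w\,(\cos\theta\,\mathsf J-i\sin\theta\,\mathsf Z).$$
Since $\theta(+\infty)$ is an odd multiple of $\pi$, we have $a[w]=\iota\, v_2(+\infty)$ with a fixed $\iota=\pm i$.

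By Lemma 7, $a[w]$ is entire in $w$, and $|a[w]|\le Ce^{\Phi/\varepsilon}$ for $\|w\|_\infty\le\varepsilon$. Cauchy's estimates give

$$\|Da[w]-Da[0]\|\le C\varepsilon^{-2}\|w\|_\infty\, e^{\Phi/\varepsilon}\qquad(\|w\|_\infty\le\varepsilon/2).\tag{17}$$

In Duhamel's formula for $Da[0]$, replace both propagators by $\mathcal U_0$. By Lemma 7,

$$\big|\varepsilon^{1/4}Da[0]w-\mathcal Tw\big|\le C\varepsilon^{1/4}e^{\Phi/\varepsilon}\|w\|_{L^2(\Gamma)},\tag{18}$$

where
$$\mathcal Tw(\lambda)=\varepsilon^{-3/4}\int_\Gamma b(x,\lambda)\,e^{p(x,\lambda)/\varepsilon}\,w(x)\,dx,\qquad b=-\iota A_0\Lambda/k .$$
By (G), $b(x_\lambda,\lambda)\ne0$.

### 5.3 Two linear lemmas

**Lemma 8.** There is a linear map $\mathcal R$ from $H(V)$ to entire functions, which decay with their derivatives in every horizontal strip, such that:

1. $|\mathcal Rg|+\varepsilon|(\mathcal Rg)'|\le C\varepsilon^{-3/4}\|g\|_V$ on $|\operatorname{Im}x|\le h$.
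2. On $\mathbb R-ih$, the $L^2$ and $L^\infty$ norms of $\mathcal Rg$ are at most $Ce^{-c/\varepsilon}\|g\|_V$.
3. $\|\mathcal Rg\|_{L^2(\Gamma)}\le C\|g\|_V$.
4. $\|\mathcal T\mathcal Rg-g\|_{V_1}\le C\varepsilon^{1/2}\|g\|_V$.

*Proof.* Define the wave packets
$$e_\mu(x)=\exp\Big(-\frac1\varepsilon\Big[p(x_\mu,\mu)+i\xi_\mu(x-x_\mu)+\tfrac12(x-x_\mu)^2\Big]\Big).$$
Put
$$\mathcal Rg=\varepsilon^{-3/4}\int_Vg(\mu)\,c_*(\mu)\,e_\mu\,d^2\mu,$$
where $d^2\mu$ is area measure and $c_*$ is a bounded function chosen below.

For $x=s+i(h-d)$,
$$|e_\mu(x)|=\exp\Big(-\frac1\varepsilon\Big[\Phi(\mu)+\tfrac12(s-s_\mu)^2+\xi_\mu d-\tfrac12d^2\Big]\Big).$$
For $0\le d\le2h$ we have $\xi_\mu d-\frac12d^2\ge\frac12\xi_\mu d$. This gives 1 and 2.

A Gaussian integral and (16) give
$$|\langle e_\mu,e_{\mu'}\rangle_{L^2(\Gamma)}|\le C\sqrt\varepsilon\, e^{-(\Phi(\mu)+\Phi(\mu')+c|\mu-\mu'|^2)/\varepsilon}.$$
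Then 3 follows from Schur's test.

For 4 we study
$$I(\lambda,\mu)=\int_\Gamma b\,e^{p(x,\lambda)/\varepsilon}e_\mu\,dx=\int_\Gamma b\,e^{P/\varepsilon}dx,$$
where $P(x)=p(x,\lambda)-p(x_\mu,\mu)-i\xi_\mu(x-x_\mu)-\frac12(x-x_\mu)^2$.

*Decay off the diagonal.* By (G), for $x=s+ih$,
$$\operatorname{Re}P\le\Phi(\lambda)-\Phi(\mu)-c(s-s_\lambda)^2-c(s_\lambda-s_\mu)^2,\qquad \operatorname{Im}P_x=\xi_\lambda-\xi_\mu+O(|s-s_\lambda|).$$
Also $P_{xx}$ is bounded in a strip about $\Gamma$. Shift $\Gamma$ by $i\tau$, where $\tau=\eta(\xi_\lambda-\xi_\mu)$ and $\eta>0$ is small and fixed. This changes $\operatorname{Re}P$ by $-\tau\operatorname{Im}P_x+O(\tau^2)$. The cross term is absorbed by the negative squares, and we gain a term $-c(\xi_\lambda-\xi_\mu)^2$. With (16),

$$|I(\lambda,\mu)|\le C\sqrt\varepsilon\;\mathcal N(\lambda,\mu),\qquad \mathcal N=e^{(\Phi(\lambda)-\Phi(\mu)-c|\lambda-\mu|^2)/\varepsilon}.\tag{19}$$

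*Near the diagonal.* For $\lambda=\mu$, the point $x_\mu$ is a nondegenerate critical point of $P$, and $\operatorname{Re}P\le-\frac12(s-s_\mu)^2$ on $\Gamma$. So for $|\lambda-\mu|\le r_1$, with $r_1<r$ small, the saddle point method gives uniformly
$$I=\sqrt\varepsilon\,\big(d_*(\lambda,\mu)+O(\varepsilon)\big)\,e^{Q(\lambda,\mu)/\varepsilon}.$$
Here $d_*$ is smooth and nonvanishing. The critical value $Q$ is real-analytic, and holomorphic in $\lambda$. Letting $\varepsilon\to0$ and comparing with (19) shows that $|e^{Q/\varepsilon}|\le\mathcal N$.

We have $Q(\mu,\mu)=0$, so $Q=(\lambda-\mu)Q_1$ with $Q_1$ holomorphic in $\lambda$. By (15), $Q_1(\mu,\mu)=p_\lambda(x_\mu,\mu)=2\partial\Phi(\mu)$. Therefore $\partial_{\bar\mu}Q_1=\frac12\Delta\Phi(\mu)$ on the diagonal.

Choose $c_*(\mu)=\Delta\Phi(\mu)/(2\pi d_*(\mu,\mu))$. For $|\lambda-\mu|\le r_1$, the kernel of $\mathcal T\mathcal R$ is then
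$$\frac1{\pi\varepsilon}\big(\partial_{\bar\mu}Q_1+O(|\lambda-\mu|+\varepsilon)\big)e^{Q/\varepsilon}.$$

Let $\chi=\chi(\mu-\lambda)$ be a cutoff supported in $|\mu-\lambda|<r_1$ and equal to $1$ for $|\mu-\lambda|\le r_1/2$. For $\lambda\in V_1$, the Cauchy–Pompeiu formula applied to $\mu\mapsto\chi ge^{Q/\varepsilon}$ reads
$$g(\lambda)=\frac1\pi\int g(\mu)\,e^{Q/\varepsilon}\Big(\frac{\chi\,\partial_{\bar\mu}Q_1}\varepsilon+\frac{\partial_{\bar\mu}\chi}{\lambda-\mu}\Big)d^2\mu .$$
So on $V_1$, the difference $\mathcal T\mathcal Rg-g$ is given by a kernel bounded by $C\varepsilon^{-1}(|\lambda-\mu|+\varepsilon)\mathcal N$. Schur's test gives 4. ∎

We use Hörmander's theorem [11] in the following form. If $\varphi$ is subharmonic on a disc and $\Delta\varphi\ge\kappa>0$, then $\bar\partial u=F$ has a solution with $\int|u|^2e^{-\varphi}\le C\kappa^{-1}\int|F|^2e^{-\varphi}$.

**Lemma 9.** There is $\delta>0$, depending only on $r$ and $c_1$, with the following property. For $\lambda_1\in V_0$ and small $\varepsilon$, there is a linear map $\mathcal E:H(V_1)\to H(V)$ of norm $O(1)$ such that $g-\mathcal Eg$ vanishes to order at least $\delta/\varepsilon$ at $\lambda_1$.

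*Proof.* Let $0\le\chi_1\le1$ be a fixed cutoff, supported in $|\lambda|<r$ and equal to $1$ near $0$. Put
$$\Psi=\Phi+2\delta\,\chi_1(\lambda-\lambda_1)\log|\lambda-\lambda_1|\le\Phi .$$
By (15), $\Delta\Psi\ge c_1/2$ if $\delta$ is small.

Let $\chi\in C_c^\infty(V_1)$ equal $1$ for $|\lambda-\lambda_0|\le2r$. Let $u$ be the solution of $\bar\partial u=g\,\bar\partial\chi$ of least norm in $L^2(V,e^{-2\Psi/\varepsilon})$. It depends linearly on $g$. Since $\Psi=\Phi$ on the support of $\bar\partial\chi$,
$$\int_V|u|^2e^{-2\Phi/\varepsilon}\le\int_V|u|^2e^{-2\Psi/\varepsilon}\le C\varepsilon\|g\|_{V_1}^2 .$$
Near $\lambda_1$ the function $u$ is holomorphic, and $|u|^2|\lambda-\lambda_1|^{-4\delta/\varepsilon}$ is integrable. So $u$ vanishes there to order greater than $2\delta/\varepsilon-1$. Put $\mathcal Eg=\chi g-u$. ∎

### 5.4 A zero of high order

**Proposition 10.** Let $f$ be as above and $\lambda_1\in V_0$. For all small $\varepsilon$ there is $w\in X_h$ with $\|w\|\le Ce^{-c/\varepsilon}$ such that the $a$-function of $A_0(1+f+w)e^{iS/\varepsilon}$ vanishes to order at least $\delta/\varepsilon$ at $\lambda_1$.

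*Proof.* For $g\in H(V)$ put
$$w_g(x)=\mathcal Rg(x)+\overline{\mathcal Rg(\bar x)}\in X_h .$$
By Lemma 8(2), the second term is exponentially small on $\Gamma$. By §4, $a[w_g]$ is the $a$-function of $A_0(1+f+w_g)e^{iS/\varepsilon}$. Define $\mathcal K(g)\in H(V_1)$ by
$$\varepsilon^{1/4}a[w_g]=g+\mathcal K(g).$$

By (14), $\|\mathcal K(0)\|_{V_1}\le Ce^{-c'/\varepsilon}$. On the ball $\|g\|_V\le\varepsilon^4$, the map $\mathcal K$ is Lipschitz with constant $O(\varepsilon^{1/4})$. To see this, split it into its linear part and a remainder.

* The linear part $\varepsilon^{1/4}Da[0]w_g-g$ has norm $O(\varepsilon^{1/4})$, by (18) and Lemma 8(2)–(4).
* The remainder has Lipschitz constant $O(\varepsilon^{1/4}\cdot\varepsilon^{-2}\cdot\varepsilon^{-3/2}\cdot\varepsilon^4)=O(\varepsilon^{3/4})$, by (17) and Lemma 8(1).

So $g\mapsto-\mathcal E\mathcal K(g)$ is a contraction of this ball. Its fixed point satisfies $\|g\|_V\le Ce^{-c'/\varepsilon}$, and $w_g$ is exponentially small in $X_h$ by Lemma 8(1). For this $g$,
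$$\varepsilon^{1/4}a[w_g]=\mathcal K(g)-\mathcal E\mathcal K(g)\quad\text{on }V_1.$$
By Lemma 9 this vanishes to order at least $\delta/\varepsilon$ at $\lambda_1$. ∎

### 5.5 The Baire argument

For $\lambda_1\in V_0$ and $j\in\mathbb N$, let $\mathcal G(\lambda_1,j)$ be the set of $f\in\mathcal B$ such that, for some $\varepsilon<1/j$, the disc $|\lambda-\lambda_1|<1/j$ contains at least $\delta/\varepsilon$ eigenvalues.

For fixed $\varepsilon$, the function $a$ is not identically zero and depends continuously on $f$. So this set is open, by Hurwitz's theorem. It is dense by Proposition 10.

Let $\mathcal G$ be the intersection of these sets over all $j$ and all $\lambda_1$ in a countable dense subset of $V_0$. By Baire's theorem it is a dense $G_\delta$. For $f\in\mathcal G$, a diagonal argument gives the conclusion for every $\lambda_1\in V_0$. ∎

## 6. Proof of Theorem 1

For a suitable $C_0$, all pairs $(\varepsilon,A_0(1+f)e^{iS/\varepsilon})$ with $f\in\mathcal B$ and $\varepsilon\le1$ lie in $\mathcal F$. Their masses are at most $M=C_0^2$.

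Put $m_0=4\delta\min_{V_0}\operatorname{Im}\lambda$. Choose $N>2M/m_0$ points $\lambda_1,\dots,\lambda_N\in V_0$ with distinct real parts. Choose $\varphi_i\in C_c^\infty(\mathbb R)$ with disjoint supports, such that $0\le\varphi_i\le1$ and $\varphi_i=1$ near $-2\operatorname{Re}\lambda_i$. There is $T>0$ such that the supremum in Theorem 3(a) is at most $m_0/2$, for all $t\ge T$ and each $\varphi_i$.

Let $f\in\mathcal G$. For each $i$, Theorem 2 gives a sequence $\varepsilon\to0$ along which $\int\varphi_i(-2\operatorname{Re}\zeta)\,d\sigma_{\varepsilon,q}\ge m_0-o(1)$. Along that sequence,

$$\int\varphi_i(x/t)\,|\psi^\varepsilon(x,t)|^2dx\ge \tfrac12m_0-o(1)\qquad\text{uniformly for }t\ge T.\tag{20}$$

Suppose $|\psi^\varepsilon(\cdot,t)|^2$ converged for some $t\ge T$. The limit would be a measure of mass at most $M$. By (20) it would give mass at least $m_0/2$ to each of $N$ disjoint sets. This is impossible, which proves (a).

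Now suppose $|\psi^\varepsilon|^2$ converged in $\mathcal D'(O)$. By Theorem 3(b), every subsequential limit on $\mathbb R\times(t_1,t_2)$ is absolutely continuous. It is therefore determined by its restriction to $O$. So the whole family converges on $\mathbb R\times(t_1,t_2)$. Test it against $\varphi_i(x/t)\chi(t)$, where $0\le\chi\in C_c^\infty(t_1,t_2)$ and $\int\chi=1$. Then (20) gives the same contradiction, which proves (b). ∎

## 7. Proof of Theorem 4

Write $k^2=(\lambda-\alpha)(\lambda-\beta)$ with $\alpha,\beta=-\frac12S'\pm iA$. These are distinct nonconstant rational functions of $w=e^{\varkappa x}$. A multiple zero occurs only if $\lambda$ is a critical value of $\alpha$ or $\beta$, or their common value at a zero of $A$. So $\Sigma_0$ is finite.

### Step 1. No period of $k\,dx$ is a nonzero constant

For $\lambda$ outside a finite set, the compact Riemann surfaces $C_\lambda$ of $k^2=(\lambda-\alpha(w))(\lambda-\beta(w))$ form a smooth projective family. We use two theorems of Deligne [6, 4.2.6 and 4.1.1] about such a family:

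* Its monodromy representation on $H^1(C_\lambda,\mathbb Q)$ is semisimple.
* Every monodromy-invariant class is the restriction of a class on a smooth compactification of the total space.

Our total space is a rational surface. Indeed, with $\tau=k/(\lambda-\beta)$ we have $\lambda=(\alpha-\tau^2\beta)/(1-\tau^2)$, so its function field is $\mathbb C(w,\tau)$. A smooth compactification thus has $H^1=0$. Hence there are no nonzero invariant classes.

At a pole of $S$ we have $k=\pm\Lambda+O(A^2/\Lambda)$. Here $A^2/\Lambda$ is holomorphic, and $\Lambda=\lambda+\frac12S'$ has no residue. So the only residues of $k\,dx$ are $\pm\lambda/\varkappa$, at the points over $w=0$ and $w=\infty$. Periods are therefore defined on $H_1(C_\lambda,\mathbb Q)$ up to multiples of $\lambda$.

Consider the classes whose period is an affine function of $\lambda$. They form a monodromy-invariant subspace, and the constant term of the period is an invariant linear functional on it. By semisimplicity this functional extends to an invariant class in $H^1(C_\lambda,\mathbb C)$. So it is zero, and every constant period vanishes.

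### Step 2. A shortest path

Let $\lambda$ range over a small closed disc $W$ about a point $\lambda_*\in\mathbb H\setminus\Sigma_0$. Give $Y$ the flat metric $|k\,dx|$.

The function $k^2$ is periodic in the imaginary direction. It has poles of order at least four at the poles of $S$. For $|\operatorname{Re}x|\ge R_0$, with $R_0$ large, a branch of $k$ equals $\lambda+O(e^{-\varkappa|\operatorname{Re}x|})$. So the metric is complete. Paths of bounded length from a fixed point stay in a compact subset of $Y$, uniformly for $\lambda\in W$.

By the Hopf–Rinow theorem on the universal cover, the homotopy class of $[-R,R]$ contains a shortest path. It is a finite chain of segments that are straight in the coordinate $z=\int k\,dx$. Its vertices are turning points, and at each vertex the flat angle on either side is at least $\pi$ [19, §8].

We claim that for large $R$ the first and last segments continue the real tails progressively. Let $x_-$ be the first point of the path with $\operatorname{Re}x=-R_0$, and let $x_+$ be the last point with $\operatorname{Re}x=R_0$. In the two outer half-planes, $z=\lambda x+O(1)$. Comparing lengths with $[-R,R]$ gives
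$$|R-x_+|+|R+x_-|\le2R+C.$$
Hence $\operatorname{Im}x_\pm=O(\sqrt R)$. The final piece is straight, and its $z$-increment is $\lambda(R-x_+)+O(1)$. This has positive imaginary part for large $R$. The same holds for the initial piece.

Fix such an $R$ for all $\lambda\in W$, and attach the real tails.

### Step 3. Removing corners

Consider a vertex at which neither adjacent segment is a Stokes line. The three Stokes rays from the vertex bound three sectors, each of flat angle $\pi$. By the angle condition, the two segments lie in different sectors.

These two sectors share a ray. A branch of $z$ maps their union, together with that ray, onto a slit disc. The sectors go to the lower and upper half-discs. Reroute the path through a point of the common ray near the vertex, using two straight segments. The new path avoids the turning point, and $\operatorname{Im}z$ is strictly monotone along it.

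If no segment is a Stokes line, this produces a progressive contour. Otherwise it produces the contour described in (a).

### Step 4. Finitely many arcs

By Step 3, for $\lambda\in\Sigma\cap W$ the shortest path contains a segment between turning points whose period $\int k\,dx$ is real and nonzero. All these segments have bounded length and lie in a fixed compact set.

Cover this set by finitely many discs in $Y$. Arrange that each turning point for $\lambda_*$ in their closures is the centre of one disc and lies outside the closures of the others. Shrink $W$ so that each of these turning points stays in its own disc and outside the others, and no new ones enter.

In each disc take the primitive $z_i(x,\lambda)$ of $k$ that vanishes at the turning point, or at the centre if there is none. It is defined up to sign. On overlaps, $z_i=\pm z_j+c_{ij}(\lambda)$ with $c_{ij}$ holomorphic near $W$.

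Each of our segments splits into a bounded number of pieces, each lying in one disc. So its period is a sum of a bounded number of terms $\pm c_{ij}(\lambda)$. Only finitely many holomorphic functions $\Pi_1,\dots,\Pi_n$ arise in this way.

Each $2\Pi_l$ is a period on $C_\lambda$: traverse the segment on one sheet and return on the other. It is nonzero at some $\lambda$, so by Step 1 it is nonconstant. Thus
$$\Sigma\cap W\subset\bigcup_l\{\operatorname{Im}\Pi_l=0\},$$
which is a finite union of analytic arcs. Being progressive is an open condition in $\lambda$, so $\Sigma$ is closed. This proves (a).

### Step 5. Asymptotics

On a progressive contour $\gamma$ we have $k/\Lambda\to1$ at both ends, so $\theta(+\infty)\in2\pi\mathbb Z$. The first diagonal entry of $\mathcal U_0$ has modulus $e^{\mathcal L/\varepsilon}$. Lemma 7 gives, locally uniformly in $\lambda$,
$$a(\lambda)=\pm\exp\Big(\frac i\varepsilon\int_\gamma(\Lambda-k)\,dx\Big)\big(1+O(\varepsilon)\big).$$
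So $a\ne0$ for small $\varepsilon$, and $\varepsilon\log|a|$ tends to the value of the functional in (b) on $\gamma$. By (13), no other contour gives a smaller value. This proves (b).

By (a), $\Sigma$ has zero area. By Lemma 5 the measures $\sigma_{\varepsilon,q}$ are tight. By (b) and (P1), every subsequential limit $\sigma$ satisfies $-K\sigma=U$ almost everywhere. By (P2) this determines $\sigma$. So the measures converge, and $\varepsilon\log|a|\to U$ in $L^1_{\rm loc}(\mathbb H)$. Taking Laplacians proves (c). ∎
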